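\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{qu}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{ntn}[theorem]{Notation}
\newenvironment{restated}[1]{\begin{trivlist}\item[\hskip\labelsep{\bfseries #1.}]\itshape}{\end{trivlist}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\St}{St}
\newcommand{\DP}[1]{\mathcal{DP}(#1)}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\yes}{\mathsf{yes}}
\newcommand{\no}{\mathsf{no}}

\title{The Diophantine Problem in regular branch groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

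\begin{abstract}
We prove that the Diophantine Problem is undecidable in every finitely generated regular branch group, even for single equations in a bounded number of variables. This covers the Gupta--Sidki, first Grigorchuk, Fabrykowski--Gupta and Hanoi Towers groups.

More generally, systems of equations are undecidable in every group of homeomorphisms of the Cantor set with a non-trivial finitely generated branching subgroup. Further examples are the Basilica group, the R\"over--Nekrashevych groups and the profinite closures of finitely generated regular branch groups. The proof constructs a finite system of equations that reproduces itself at smaller and smaller scales.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Diophantine Problem} $\DP{G}$ of a finitely generated group $G$ asks whether a given finite system of equations with constants in $G$ has a solution in $G$. We study this problem for self-similar groups acting on rooted trees and, more generally, for groups that contain small copies of themselves.

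The classical branch groups are algorithmically well behaved. The word and conjugacy problems are decidable in the first Grigorchuk group and in the Gupta--Sidki groups \cite{BGS,GW}. Lysenok, Miasnikov and Ushakov \cite{LMU} gave an algorithm for all quadratic equations in the first Grigorchuk group, and their methods were developed further in \cite{BGL}. On the negative side, there are specially constructed branch groups with undecidable word problem \cite{BGS}, and others with decidable word problem and undecidable conjugacy problem \cite{BS}. For the Grigorchuk group and related branch groups, Ciobanu, Gray and Levine \cite{CGL} single out the decidability of $\DP{G}$ as an important open question.

We answer this question for the whole class of regular branch groups.

\begin{theorem}\label{thm:branch}
Let $G$ be a finitely generated regular branch group, or a subgroup of finite index in such a group. Then $\DP{G}$ is undecidable. Moreover, there is a number $t$ such that no algorithm decides whether a single equation over $G$ in $t$ variables has a solution.
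\end{theorem}

We make no assumption on torsion, contraction or the congruence subgroup property, and $G$ need not be generated by a finite automaton. The theorem applies, for instance, to:
\begin{itemize}
\item[(i)] the Gupta--Sidki $p$-groups, the Fabrykowski--Gupta group, and all other GGS groups on the $p$-adic tree with non-constant defining vector \cite{FZ};
\item[(ii)] the first Grigorchuk group \cite{BGS};
\item[(iii)] the Hanoi Towers group on three pegs \cite{GS};
\item[(iv)] the iterated monodromy group of $z^2+i$ \cite{GSS}.
\end{itemize}
The problem with abelianisation constraints studied in \cite{CGL} contains $\DP{G}$, so it too is undecidable in all these groups.

Theorem \ref{thm:branch} comes from a statement about the branching subgroup alone. Let $X$ be a finite alphabet and let $X^\omega$ be the Cantor set of infinite words over $X$. We call a group $K\leq\Homeo(X^\omega)$ \emph{branching} if, for every $x\in X$ and $k\in K$, it contains the homeomorphism that acts as $k$ on $xX^\omega$ and trivially elsewhere. Two disjoint sets are \emph{recursively inseparable} if no computable set contains one and is disjoint from the other.

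\begin{theorem}\label{thm:main}
Let $K\leq\Homeo(X^\omega)$ be a non-trivial finitely generated branching group. There is a finite system of equations $\E(Z,Y)$ over $K$, in tuples of variables $Z$ and $Y$, such that the sets
\[
\{p \mid \E(p,Y)\text{ has a solution in }K\}
\quad\text{and}\quad
\{p \mid \E(p,Y)\text{ has no solution in }\Homeo(X^\omega)\}
\]
are recursively inseparable. Here $p$ ranges over tuples of words in the generators of $K$.
\end{theorem}

Thus one fixed system with parameters is undecidable in \emph{every} group between $K$ and $\Homeo(X^\omega)$. For groups acting on the rooted tree $X^*$, one equation is enough.

\begin{theorem}\label{thm:single}
If $K\leq\Aut(X^*)$, then Theorem \ref{thm:main} holds with a single equation in place of $\E$, and with $\Aut(X^*)$ in place of $\Homeo(X^\omega)$.
\end{theorem}

These theorems reach beyond branch groups. The case of Thompson's group $F$ below is due to Elliott and Levine \cite{EL}, whose proof is different.

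\begin{cor}\label{cor:examples}
The solvability of single equations is undecidable in the Basilica group. The Diophantine Problem is undecidable in Thompson's groups $F$, $T$ and $V$, and in every finitely generated R\"over--Nekrashevych group.
\end{cor}

They also apply to solutions in finite quotients. We write $\St_G(n)$ for the stabiliser in $G$ of the $n$th level of the tree.

\begin{cor}\label{cor:finite}
Let $G$ be a finitely generated regular branch group. No algorithm decides whether an equation over $G$ is solvable in every finite quotient of $G$, and none decides whether it is solvable in every $G/\St_G(n)$. If $G$ has decidable word problem, then some equation is solvable in every $G/\St_G(n)$ but not in $G$.
\end{cor}

Many branch groups contain every finite $p$-group, and Kharlampovich \cite{Kha} showed that the universal theory of finite nilpotent groups is undecidable. That result depends on inequations, however. The difficulty with equations alone is to prevent a solution from becoming trivial below some level of the tree, since the constants of a system have only finitely many scales built into them.

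We overcome this by making some of the variables carry copies of the generators of $K$. Equations \emph{without constants} then use these copies to impose the original equations \emph{with constants} one scale further down. This forces new copies of the generators, and the process repeats. A queue machine makes one step at each scale, and the process can end only if the machine accepts.

\subsection*{Connections to computer science}
The idea of finitely many local rules that force a copy of themselves at the next scale is borrowed from Kleene's recursion theorem and from the fixed-point tile sets of Durand, Romashchenko and Shen \cite{DRS}. We combine it with the standard technique of recognising supports through centralisers, as in the work of Rubin \cite{Rubin} and, for branch groups, Wilson \cite{Wilson}. We do not use Hilbert's 10th problem. The only external input to Theorems \ref{thm:branch}--\ref{thm:single} is the existence of a pair of recursively inseparable, recursively enumerable sets.

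\section{Preliminaries}

\subsection{Equations}
An \emph{equation over} a group $K$ has the form $\lambda=1$, where $\lambda$ is a word in variables and in constants from $K$. We may look for solutions in any group containing $K$. An equation without constants is preserved by every homomorphism.

We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}h^{-1}gh$. Products, inverses and homomorphisms are applied to tuples coordinatewise, and $1$ also denotes a tuple of identities. A tuple is said to have a property, such as preserving a set, if all its coordinates do.

\subsection{Branching groups}
Fix a finite alphabet $X$ with $|X|\geq2$, and let $\HH=\Homeo(X^\omega)$ act on the right. An element $g\in\HH$ is \emph{supported in} a set $C$ if it fixes every point outside $C$, and it \emph{preserves} $C$ if $Cg=C$. Elements supported in disjoint sets commute.

For a finite word $v\in X^*$, let $[v]=vX^\omega$ be the corresponding \emph{cylinder}. For $g\in\HH$, let $v*g$ be the element supported in $[v]$ that sends $v\xi$ to $v(\xi g)$. Thus $K\leq\HH$ is branching when $x*K\leq K$ for all $x\in X$, and in that case $v*K\leq K$ for all $v\in X^*$.

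The automorphism group $\Aut(X^*)$ of the rooted tree $X^*$ is a compact subgroup of $\HH$. The \emph{section} $g_v$ of $g\in\Aut(X^*)$ at a vertex $v$ is defined by $(v\xi)g=(vg)(\xi g_v)$. We have $(v*h)^g=(vg)*h^{g_v}$.

\begin{dfn}
A group $G\leq\Aut(X^*)$ is \emph{self-similar} if it contains all sections of its elements. It is \emph{regular branch} if it is self-similar, acts transitively on every level $X^n$, and has a branching subgroup of finite index.
\end{dfn}

From now until the end of Section \ref{sec:single}, $K\leq\HH$ is a non-trivial branching group generated by a tuple $f=(f_1,\ldots,f_r)$.

\begin{lem}\label{lem:centraliser}
Let $g\in\HH$ and $v\in X^*$. Then $g$ fixes $[v]$ pointwise if and only if $[g,v*f_j]=1$ for all $j$. In particular, the centraliser of $K$ in $\HH$ is trivial.
\end{lem}

\begin{proof}
If $g$ fixes $[v]$ pointwise, then $g$ and $v*f_j$ are supported in disjoint sets. If $g$ moves a point of $[v]$, then there is a cylinder $[u]\subseteq[v]$ disjoint from $[u]g$. For $1\neq k\in K$, the element $u*k$ lies in $v*K$ and does not commute with $g$. The last statement is the case where $v$ is empty.
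\end{proof}

\begin{lem}\label{lem:displace}
For every $N$ there are $w\in X^*$ and $\alpha_0,\ldots,\alpha_N\in K$, with $\alpha_0=1$, such that the sets $[w]\alpha_i$ are pairwise disjoint.
\end{lem}

\begin{proof}
For $N=0$ take the empty word. Choose $1\neq k\in K$ and a cylinder $[v]$ disjoint from $[v]k$. If $\alpha_0,\ldots,\alpha_N$ move $[w]$ to pairwise disjoint sets, then the $2N+2$ elements $v*\alpha_i$ and $(v*\alpha_i)k$ move $[vw]$ to pairwise disjoint sets. The lemma follows by induction.
\end{proof}

\subsection{Queue machines}
A \emph{queue machine} has a finite alphabet $A$, a finite set of states $Q$ containing three distinct states $q_0$, $\yes$ and $\no$, and a transition function
\[
\delta\colon (Q\setminus\{\yes,\no\})\times A\to Q\times A^*.
\]
A \emph{configuration} is a pair $(q,u)\in Q\times A^*$. If $\delta(q,x)=(q',v)$, then the \emph{successor} of $(q,xu)$ is $(q',uv)$. The machine \emph{accepts} $u$ if its run from $(q_0,u)$ reaches $(\yes,\varepsilon)$, where $\varepsilon$ is the empty word. It \emph{rejects} $u$ if this run reaches the state $\no$.

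The following is standard and goes back to Post; see \cite{Minsky}. We recall the simulation to account for our convention on acceptance.

\begin{lem}\label{lem:queue}
There is a queue machine whose sets of accepted and rejected words are recursively inseparable.
\end{lem}

\begin{proof}
There is a Turing machine for which the inputs with answer `yes' and the inputs with answer `no' form recursively inseparable sets \cite[\S7.7]{Rogers}. Store its configuration in the queue, as a word containing one state symbol and followed by an end marker. One step of the Turing machine changes this word only next to the state symbol, possibly adding a blank. So the queue machine can write the new word while reading the old one, holding a bounded delay in its finite control.

If the Turing machine answers `no', the queue machine enters the state $\no$. If it answers `yes', the queue machine finishes its current pass and then erases the queue, entering the state $\yes$ as it erases the marker.
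\end{proof}

\section{A self-reproducing system of equations}\label{sec:system}

This section contains the main construction. We first fix several disjoint copies of the Cantor set inside itself, and show that equations can compare homeomorphisms on these copies.

\begin{ntn}\label{ntn:positions}
Fix $N\geq7$, and take $w$ and $\alpha_0,\ldots,\alpha_N$ from Lemma \ref{lem:displace}. For $0\leq i\leq N$ and $h\in\HH$ put
\[
C_i=[w]\alpha_i,\qquad \varphi_i(h)=(w*h)^{\alpha_i}.
\]
The sets $C_i$ are clopen and pairwise disjoint. The map $\varphi_i$ is an isomorphism from $\HH$ onto the group of elements supported in $C_i$, and $\varphi_i(K)\leq K$.

If $g$ preserves $C_i$, let $\pi_i(g)$ be the unique $h\in\HH$ such that $g$ agrees with $\varphi_i(h)$ on $C_i$. Then $\pi_i$ is a homomorphism from the setwise stabiliser of $C_i$ to $\HH$. Moreover,
\begin{equation}\label{eq:transport}
\text{if $g$ preserves $C_0$, then $g^{\alpha_i}$ preserves $C_i$ and }\pi_i(g^{\alpha_i})=\pi_0(g).
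\end{equation}
\end{ntn}

\begin{lem}\label{lem:tests}
Let $g,h\in\HH$.
\begin{enumerate}
\item The elements $g$ and $h$ agree on $C_i$ if and only if $[gh^{-1},\varphi_i(f_j)]=1$ for all $j$.
\item The element $g$ preserves $C_0$ if and only if
\[
[\varphi_0(f_j)^{g},\,u*f_k]=1\quad\text{and}\quad[\varphi_0(f_j)^{g^{-1}},\,u*f_k]=1
\]
for all $j,k$ and all words $u\neq w$ of the same length as $w$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is Lemma \ref{lem:centraliser}, conjugated by $\alpha_i$.

For (2), if $g$ preserves $C_0$ then the two entries of each commutator are supported in disjoint sets. Conversely, suppose that the equations hold. By Lemma \ref{lem:centraliser}, the group $\varphi_0(K)^g$ is supported in $C_0$. Hence $g$ maps every point moved by $\varphi_0(K)$ into $C_0$. These points are dense in $C_0$, because each cylinder in $C_0$ supports a non-trivial element of $\varphi_0(K)$. As $C_0$ is closed, $C_0g\subseteq C_0$. The same argument applies to $g^{-1}$.
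\end{proof}

Next we define the processes that our equations will simulate.

\begin{dfn}
Let $s\geq r$. A \emph{rule} is a pair $(W,R)$ of finite tuples of words in $s$ variables with constants in $K$, where $W$ has $s$ coordinates. For $P,P'\in K^s$ we write $P\to P'$ if
\[
R(P)=1,\qquad W(P)\text{ preserves }C_0,\qquad \pi_0(W(P))=P'.
\]
A tuple $P\in K^s$ is \emph{live} if its first $r$ coordinates are $f_1,\ldots,f_r$.
\end{dfn}

\begin{proposition}\label{prop:reproduce}
For every rule $(W,R)$ there is a finite system $\E(Z,Y)$ over $K$, where $Z$ consists of $s$ variables and $Y$ of $7s$ variables, with the following property. Suppose that $P_0\to P_1\to\cdots\to P_n$, where $n\geq1$ and $P_0,\ldots,P_{n-1}$ are live.
\begin{enumerate}
\item If $P_n=1$, then $\E(P_0,Y)$ has a solution in $K$.
\item If $P_n$ is live and $R(P_n)\neq1$, then $\E(P_0,Y)$ has no solution in $\HH$.
\end{enumerate}
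\end{proposition}

\begin{proof}
Write $Y=(Y_1,\ldots,Y_7)$, where $Y_i=(Y_{i,1},\ldots,Y_{i,s})$. Arithmetic on the subscripts $1,\ldots,7$ is modulo $7$, with values in $\{1,\ldots,7\}$. The subscript $0$ takes no part in this arithmetic.

\smallskip
\emph{The system.} For $1\leq i\leq7$, Lemma \ref{lem:tests} provides a finite system $\Lambda_i(Z,Y_i)$ over $K$, with no further variables, which expresses the following conditions:
\begin{itemize}
\item[(a)] $R(Z)=1$;
\item[(b)] $Y_i$ preserves $C_0$;
\item[(c)] $Y_i$ agrees with $Y_i^{\alpha_i}$ on $C_i$;
\item[(d)] $Y_i$ agrees with $W(Z)^{\alpha_l}$ on $C_l$, for $l=i-1$ and for $l=i-3$.
\end{itemize}
Suppose that $P\to P'$. By \eqref{eq:transport}, a tuple $y_i\in\HH^s$ satisfies $\Lambda_i(P,y_i)$ if and only if it preserves each of $C_0$, $C_i$, $C_{i-1}$, $C_{i-3}$, and
\begin{equation}\label{eq:shape}
\pi_i(y_i)=\pi_0(y_i),\qquad \pi_{i-1}(y_i)=\pi_{i-3}(y_i)=P'.
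\end{equation}

Now let $\lambda(Z,Y_i)=1$ be an equation of $\Lambda_i$. Write each constant in $\lambda$ as a word in $f_1,\ldots,f_r$, and replace $f_j$ by the $j$th variable of $Z$. This gives a word $\tilde\lambda(Z,Y_i)$ without constants, and
\begin{equation}\label{eq:live}
\tilde\lambda(P,y_i)=\lambda(P,y_i)\qquad\text{for every live $P$ and every }y_i\in\HH^s.
\end{equation}
Let $\Gamma_i(Y)$ consist of the equations
\begin{equation}\label{eq:gamma}
\bigl[\,[\,\tilde\lambda(Y_{i+1},Y_i),\;Y_{i+1,j}\,],\;Y_{i+3,k}\,\bigr]=1,
\end{equation}
for all equations $\lambda=1$ of $\Lambda_i$ and all $1\leq j,k\leq r$. Note that $\Gamma_i$ has no constants, and involves only $Y_i$, $Y_{i+1}$ and $Y_{i+3}$. We define
\[
\E(Z,Y)=\bigwedge_{i=1}^7\bigl(\Lambda_i(Z,Y_i)\wedge\Gamma_i(Y)\bigr).
\]

\smallskip
\emph{Proof of (2).} We claim that if $P\to P'$ with $P'$ live, and $\E(P,Y)$ has a solution in $\HH$, then so does $\E(P',Y)$.

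Let $y=(y_1,\ldots,y_7)$ be a solution of $\E(P,Y)$. Every $y_i$ preserves $C_0$, so we may put $y_i'=\pi_0(y_i)$. Since $\pi_0$ is a homomorphism and $\Gamma_i$ has no constants, $y'=(y_1',\ldots,y_7')$ satisfies every $\Gamma_i$.

Fix $i$. By \eqref{eq:shape}, applied to $y_i$, $y_{i+1}$ and $y_{i+3}$, these three tuples preserve $C_i$, and
\[
\pi_i(y_i)=y_i',\qquad \pi_i(y_{i+1})=\pi_i(y_{i+3})=P'.
\]
Apply $\pi_i$ to \eqref{eq:gamma}. As $P'$ is live, \eqref{eq:live} gives
\[
\bigl[\,[\lambda(P',y_i'),f_j],\,f_k\,\bigr]=1\qquad\text{for all }j,k.
\]
The centraliser of $K$ is trivial, so $[\lambda(P',y_i'),f_j]=1$ for all $j$. For the same reason, $\lambda(P',y_i')=1$. Hence $\Lambda_i(P',y_i')$ holds, and $y'$ is a solution of $\E(P',Y)$. This proves the claim.

Under the hypothesis of (2), a solution of $\E(P_0,Y)$ therefore yields a solution of $\E(P_n,Y)$. This is impossible, because $\E(P_n,Y)$ contains the condition $R(P_n)=1$.

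\smallskip
\emph{Proof of (1).} We build a solution from the smallest scale upwards. Put $y_i^{(n)}=1$, and for $m=n-1,\ldots,0$ put
\begin{equation}\label{eq:model}
y_i^{(m)}=\varphi_0\bigl(y_i^{(m+1)}\bigr)\;\varphi_i\bigl(y_i^{(m+1)}\bigr)\;\varphi_{i-1}(P_{m+1})\;\varphi_{i-3}(P_{m+1}).
\end{equation}
All these tuples lie in $K^s$. The four factors in \eqref{eq:model} are supported in disjoint sets, so \eqref{eq:shape} shows that
\begin{equation}\label{eq:lambdaholds}
\Lambda_i\bigl(P_m,y_i^{(m)}\bigr)\text{ holds for all $i$ and all }m<n.
\end{equation}

It remains to show that $y^{(m)}=(y^{(m)}_1,\ldots,y^{(m)}_7)$ satisfies every $\Gamma_i$. We use downward induction on $m$. The case $m=n$ is clear, since $\Gamma_i$ has no constants. Let $m<n$. All coordinates of $y^{(m)}$ lie in the direct product $\varphi_0(K)\times\cdots\times\varphi_7(K)$. So it suffices to check \eqref{eq:gamma} after applying each of $\pi_0,\ldots,\pi_7$.

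Case 1: the map $\pi_0$. It sends $y^{(m)}$ to $y^{(m+1)}$, which satisfies $\Gamma_i$ by induction.

Case 2: the map $\pi_i$. It sends $y_i^{(m)}$ to $y_i^{(m+1)}$, and sends both $y_{i+1}^{(m)}$ and $y_{i+3}^{(m)}$ to $P_{m+1}$. If $m+1=n$, then $P_{m+1}=1$ and the commutator in \eqref{eq:gamma} vanishes. Otherwise $P_{m+1}$ is live, and $\tilde\lambda(P_{m+1},y_i^{(m+1)})=1$ by \eqref{eq:live} and \eqref{eq:lambdaholds}.

Case 3: a map $\pi_l$ with $l\notin\{0,i\}$. By \eqref{eq:model},
\[
\pi_l\bigl(y_{i+1}^{(m)}\bigr)=1\ \text{ unless }\ l\in\{i+1,i-2\},
\qquad
\pi_l\bigl(y_{i+3}^{(m)}\bigr)=1\ \text{ unless }\ l\in\{i+3,i+2\}.
\]
These two sets are disjoint modulo $7$. Hence at least one of $Y_{i+1,j}$ and $Y_{i+3,k}$ takes the value $1$, and again the commutator vanishes.

Thus $y^{(0)}$ is a solution of $\E(P_0,Y)$ in $K$.
\end{proof}

The sets $\{i,i-1,i-3\}$ are the lines of the Fano plane, so any two of them meet in exactly one point. This is what makes $\Gamma_i$ effective on $C_i$ and vacuous on the other six copies.

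\section{Undecidability for groups with a branching subgroup}\label{sec:machine}

We now find a rule that runs a queue machine. The queue is stored as the address of a small copy of $f$. Passing to the next scale removes the first letter of this address, and substituting the copy into suitable words appends letters at the other end.

Fix the machine of Lemma \ref{lem:queue}. Take $N\geq\max\{7,|A|-1\}$ in Notation \ref{ntn:positions}, and identify $A$ with a subset of $\{0,\ldots,N\}$. For a word $u=x_1\cdots x_m$ over $\{0,\ldots,N\}$, put
\[
\varphi_u(h)=\varphi_{x_1}(\varphi_{x_2}(\cdots\varphi_{x_m}(h)\cdots)),
\]
with $\varphi_\varepsilon$ the identity. Each $\varphi_u$ is an injective homomorphism that maps $K$ into $K$.

Since $f$ generates $K$, for each word $v$ there is an $r$-tuple $\sigma_v$ of words in $r$ variables, without constants, such that $\sigma_v(f)=\varphi_v(f)$. As $\varphi_u$ is a homomorphism,
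\begin{equation}\label{eq:append}
\sigma_v(\varphi_u(f))=\varphi_u(\sigma_v(f))=\varphi_{uv}(f),\qquad\text{and}\qquad\sigma_v(1)=1.
\end{equation}
Having fixed $\sigma_x$ for single letters $x$, we can compute $\sigma_v$ from $v$ by repeated substitution.

Let $s=r(1+|Q|)$, and write an $s$-tuple as $(B,(D_q)_{q\in Q})$, where $B$ and the $D_q$ are $r$-tuples. The \emph{code} $P(q,u)$ of a configuration $(q,u)$ is the live tuple with
\[
B=f,\qquad D_q=\varphi_u(f),\qquad D_{q'}=1\ \text{ for }q'\neq q.
\]
Define a rule by $R=D_{\no}$ and $W=(W_B,(W_{q'})_{q'\in Q})$, where
\begin{equation}\label{eq:rule}
W_B=\varphi_0(f)\,\sigma_0(D_{\yes})^{-1},
\qquad
W_{q'}=\prod_{\delta(q,x)=(q',v)}\sigma_v(D_q)^{\alpha_x^{-1}}.
\end{equation}
The product runs, in any fixed order, over the pairs $(q,x)$ whose transition leads to $q'$.

\begin{lem}\label{lem:simulate}
For this rule the following hold.
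\begin{enumerate}
\item If a configuration $c$ has successor $c'$, then $P(c)\to P(c')$.
\item $P(\yes,\varepsilon)\to1$.
\item $R(P(\no,u))\neq1$ for every $u\in A^*$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $c=(q,xu)$ and $\delta(q,x)=(q',v)$, and evaluate the rule at $P(c)$. We have $D_{\yes}=D_{\no}=1$. So $R=1$ and $W_B=\varphi_0(f)$, whence $\pi_0(W_B)=f$.

In the products in \eqref{eq:rule}, every factor belonging to a state other than $q$ is trivial. Consider the factor belonging to a pair $(q,x')$, and let $v'$ be the word appended by $\delta(q,x')$. By \eqref{eq:append} this factor is
\[
\varphi_{xuv'}(f)^{\alpha_{x'}^{-1}},
\]
which is supported in $C_x\alpha_{x'}^{-1}$. If $x'\neq x$, this set is disjoint from $C_{x'}\alpha_{x'}^{-1}=C_0$, so the factor fixes $C_0$ pointwise. If $x'=x$, the factor equals $\varphi_0(\varphi_{uv}(f))$, and it occurs in $W_{q'}$. Thus $W$ preserves $C_0$, we have $\pi_0(W_{q'})=\varphi_{uv}(f)$, and $\pi_0(W_{q''})=1$ for $q''\neq q'$. That is, $\pi_0(W)=P(q',uv)$.

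For (2), we have $D_{\yes}=f$, and all other $D_q$ are trivial. Hence $R=1$ and $W_B=\varphi_0(f)\sigma_0(f)^{-1}=1$. No transition starts at $\yes$, so every $W_{q'}$ is trivial too.

For (3), note that $R(P(\no,u))=\varphi_u(f)$, which is non-trivial since $\varphi_u$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\E(Z,Y)$ be the system that Proposition \ref{prop:reproduce} associates with the rule above. For $u\in A^*$, let $p_u=P(q_0,u)$. Since $\varphi_u(f)=\sigma_u(f)$, we can compute $p_u$ from $u$ as a tuple of words in $f$.

If the machine accepts $u$, then Lemma \ref{lem:simulate}(1) and (2) give a chain $p_u\to\cdots\to P(\yes,\varepsilon)\to1$, in which all terms but the last are live. By Proposition \ref{prop:reproduce}(1), the system $\E(p_u,Y)$ has a solution in $K$.

If the machine rejects $u$, then we obtain a chain $p_u\to\cdots\to P(\no,u')$ of live tuples. By Lemma \ref{lem:simulate}(3) and Proposition \ref{prop:reproduce}(2), the system $\E(p_u,Y)$ has no solution in $\HH$.

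So a computable set separating the two sets in the theorem would, through the map $u\mapsto p_u$, separate the accepted words from the rejected words. This contradicts Lemma \ref{lem:queue}.
\end{proof}

\section{Single equations}\label{sec:single}

In this section $K\leq\Aut(X^*)$. To merge several equations into one, we move their values into disjoint subtrees and multiply them. This requires all variables to fix a given vertex, which we arrange by raising them to a large power. Long cycles ensure that taking the power loses no information.

We use the following identity, valid in any group:
\begin{equation}\label{eq:power}
(h\beta)^e=h\,h^{\beta^{-1}}\cdots h^{\beta^{-(e-1)}}\,\beta^e.
\end{equation}

\begin{lem}\label{lem:cycles}
The elements of $K$ have arbitrarily long cycles on the vertices of $X^*$.
\end{lem}

\begin{proof}
Otherwise, choose $\beta\in K$ and a vertex $u$ on a cycle of $\beta$ whose length $e$ is as large as possible. By maximality, $\beta^e$ fixes every vertex below $u$. Let $1\neq k\in K$ and put $g=(u*k)\beta\in K$. The cycle of $g$ through $u$ has length $e$, and by \eqref{eq:power} the section of $g^e$ at $u$ is $k$. So some vertex below $u$ lies on a longer cycle of $g$, a contradiction.
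\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:single}]
Let the system of Theorem \ref{thm:main} consist of the equations $\rho_1=1,\ldots,\rho_m=1$, in the parameters $Z$ and the individual variables $Y_1,\ldots,Y_t$. Put $M=rm+r^2t$.

By Lemma \ref{lem:displace}, there are a vertex $v$ and elements $\gamma_1,\ldots,\gamma_M\in K$ such that the cylinders $[v]\gamma_i$ are pairwise disjoint. Let $e=(|X|^{|v|})!$, so that $g^e$ fixes $v$ for every $g\in\Aut(X^*)$. By Lemma \ref{lem:cycles} and the inclusion $v*K\leq K$, there are $\beta\in K$ and a vertex $z$ below $v$ lying on a cycle of $\beta$ of length at least $e$. Define
\[
\theta(U)=U^e\beta^{-e}.
\]
Every value of $\theta$ on $\Aut(X^*)$ fixes $v$. Furthermore, \eqref{eq:power} shows that
\begin{equation}\label{eq:theta}
\theta((z*y)\beta)\text{ fixes $z$ and has section $y$ at $z$, for every }y\in K,
\end{equation}
because the vertices $z,z\beta^{-1},\ldots,z\beta^{-(e-1)}$ are distinct.

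Let $d_k\in K$ be the product of the elements $u*f_k$, over all vertices $u\neq z$ below $v$ on the level of $z$. Let $\rho_i'$ be obtained from $\rho_i$ by replacing each constant $c$ by $z*c$, and each variable $Y_l$ by $\theta(U_l)$. Consider the words
\begin{align}
&\bigl[(z*f_j)^{\theta(U_l)},\,d_k\bigr] &&(1\leq j,k\leq r,\ 1\leq l\leq t),\label{eq:test1}\\
&\bigl[\rho_i',\,z*f_k\bigr] &&(1\leq k\leq r,\ 1\leq i\leq m).\label{eq:test2}
\end{align}
List them as $\tau_1,\ldots,\tau_M$. Our single equation is
\begin{equation}\label{eq:single}
\tau_1^{\gamma_1}\tau_2^{\gamma_2}\cdots\tau_M^{\gamma_M}=1.
\end{equation}

Let $p$ be a tuple over $K$, and give $Z$ the value $z*p$. For any values of the $U_l$ in $\Aut(X^*)$, the elements $\theta(U_l)$ and $\rho_i'$ fix $v$, so every $\tau_i$ is supported in $[v]$. The factors of \eqref{eq:single} are therefore supported in disjoint sets. Hence \eqref{eq:single} holds if and only if every $\tau_i$ is trivial.

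Suppose that $(y_1,\ldots,y_t)$ is a solution of $\E(p,Y)$ in $K$, and put $U_l=(z*y_l)\beta\in K$. By \eqref{eq:theta}, each $\theta(U_l)$ fixes $z$, so the words \eqref{eq:test1} vanish. Each $\rho_i'$ fixes $z$ and has trivial section there, so the words \eqref{eq:test2} vanish. Thus \eqref{eq:single} has a solution in $K$.

Conversely, suppose that \eqref{eq:single} has a solution in $\Aut(X^*)$. Assume that some $\theta(U_l)$ sends $z$ to a vertex $u\neq z$, and let $h$ be its section at $z$. Then $u$ lies below $v$, and $(z*f_j)^{\theta(U_l)}=u*f_j^h$. By \eqref{eq:test1}, each $f_j^h$ centralises $K$. This contradicts Lemma \ref{lem:centraliser}, since $K\neq1$. So every $\theta(U_l)$ fixes $z$. By \eqref{eq:test2} and Lemma \ref{lem:centraliser}, every $\rho_i'$ has trivial section at $z$. The sections of the $\theta(U_l)$ at $z$ therefore form a solution of $\E(p,Y)$ in $\Aut(X^*)$.

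Finally, each $z*f_j$ is a fixed word in $f$, so the map $p\mapsto z*p$ is computable on words. A computable set separating the two sets for \eqref{eq:single} would thus give one for $\E$, contradicting Theorem \ref{thm:main}.
\end{proof}

\section{Branch groups and their finite quotients}

We can now deduce the remaining results of the introduction.

\begin{restated}{Theorem \ref{thm:branch}}
Let $G$ be a finitely generated regular branch group, or a subgroup of finite index in such a group. Then $\DP{G}$ is undecidable. Moreover, there is a number $t$ such that no algorithm decides whether a single equation over $G$ in $t$ variables has a solution.
\end{restated}

\begin{proof}
Let $G$ have finite index in a finitely generated regular branch group with branching subgroup $L$ of finite index. Then $L$ is infinite and finitely generated. Put $n=[L:L\cap G]$, and let $K$ be the intersection of all subgroups of index at most $n$ in $L$. There are only finitely many of these, so $K$ is a non-trivial finitely generated subgroup of $G$.

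We check that $K$ is branching. Let $x\in X$, and let $J\leq L$ have index at most $n$. The preimage of $J$ under the endomorphism $g\mapsto x*g$ of $L$ has index at most $n$, so it contains $K$. Hence $x*K\leq J$ for every such $J$, and $x*K\leq K$.

Now take the equation given by Theorem \ref{thm:single}. As $K\leq G\leq\Aut(X^*)$, the set of parameters for which it is solvable in $G$ separates the two sets in that theorem. So this set is not computable. Words in the generators of $K$ can be rewritten effectively in the generators of $G$, and the result follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
The derived subgroup of the Basilica group is non-trivial and branching \cite{GZ}, and it is finitely generated \cite{Francoeur}. So Theorem \ref{thm:single} applies.

In its standard action on $\{0,1\}^\omega$, the finitely generated group $F$ is branching, and $F\leq T\leq V$. A R\"over--Nekrashevych group over an alphabet $X$ contains the Higman--Thompson group of all prefix replacement maps of $X^\omega$, which is also finitely generated and branching. So Theorem \ref{thm:main} applies to these groups.
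\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Let $K\leq G$ be a branching subgroup of finite index. For an equation over $K$, each of the following statements implies the next:
\begin{enumerate}
\item it is solvable in $K$;
\item it is solvable in every finite quotient of $G$;
\item it is solvable in every $G/\St_G(n)$;
\item it is solvable in $\Aut(X^*)$.
\end{enumerate}
For the last implication, choose a tuple in $G$ solving the equation modulo $\St_G(n)$ for each $n$, and pass to a convergent subsequence. By Theorem \ref{thm:single}, neither (2) nor (3) is decidable.

Suppose that $G$ has decidable word problem, and that every equation solvable in all $G/\St_G(n)$ is solvable in $G$. The groups $G/\St_G(n)$ can be computed from the first-level permutations and sections of the generators. Given an equation, we could then search in parallel for a solution in $G$ and for a level $n$ with no solution in $G/\St_G(n)$. Exactly one search would terminate, contradicting Theorem \ref{thm:branch}.
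\end{proof}

\section{Remarks and open questions}

Theorems \ref{thm:main} and \ref{thm:single} do not require the ambient group to be finitely generated. For example, single equations with constants from a Gupta--Sidki group are undecidable in its closure, in the group of all finite-state automorphisms of the tree, and in $\Aut(X^*)$ itself.

Self-similarity is used in an essential way, since the same finitely many words must produce the next copy of the generators at every scale. Our results therefore do not cover all finitely generated branch groups. In particular, they do not apply directly to the Grigorchuk groups $G_\omega$ defined by computable sequences $\omega$ that are not eventually periodic.

\begin{qu}
Is there a finitely generated branch group with decidable Diophantine Problem?
\end{qu}

Finite generation of the branching subgroup is automatic for finitely generated regular branch groups. For the Basilica group it is a separate theorem.

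\begin{qu}
Let $G\leq\Aut(X^*)$ be a finitely generated self-similar group with a non-trivial branching subgroup that is not assumed to be finitely generated. Is $\DP{G}$ undecidable?
\end{qu}

Our equation has many variables, and each occurs many times. By \cite{LMU}, no quadratic equation can play the same role in the first Grigorchuk group.

\begin{qu}
What is the least number of variables for which single equations are undecidable in a Gupta--Sidki group? Are equations in one variable decidable?
\end{qu}

\end{document}
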